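\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\K}{\mathcal K}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Res}{\operatorname{Res}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\dbar}{\bar\partial}

\title{Analytic Torsion of Quasi-Homogeneous Singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For a quasi-homogeneous polynomial $f$ on $\C^n$ with an isolated critical point, we prove a theorem of Cheeger--M\"uller type. The BCOV-type analytic torsion of the Witten Laplacian of $f$ equals a regularized Reidemeister torsion of the Koszul complex of $f$, times an explicit constant. The theorem is equivariant and needs no Calabi--Yau condition. It gives a finite formula for the torsion in terms of determinants and oscillatory integrals. As an application, we extend the genus one Calabi--Yau/Landau--Ginzburg correspondence to smooth hypersurfaces in weighted projective spaces with pairwise coprime weights.
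\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Analytic torsion is a combination of regularized determinants of Laplacians, introduced by D. B. Ray and I. M. Singer \cite{RS}. On a closed manifold, the theorem of J. Cheeger \cite{Ch} and W. M\"uller \cite{Mu} reduces it to linear algebra and the $L^2$ metric on cohomology. On a noncompact manifold, a discrete spectrum can be recovered by a Witten deformation. X. Dai and J. Yan \cite{DY} developed the heat kernel theory for this setting. X. Dai and D. Liu \cite{DL} then computed the torsion of an even rank vector bundle over an odd-dimensional base with the potential $|y|^2/2$, for which each fiber is a harmonic oscillator.

Degenerate potentials arise in Landau--Ginzburg models. Let $f$ be a polynomial on $\C^n$ with an isolated critical point at $0$, such that
\[
f(t^{q_1}z_1,\dots,t^{q_n}z_n)=tf(z),\qquad q_j\in\mathbb Q\cap(0,\tfrac12].
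\]
Let $g=\operatorname{diag}(\lambda_1,\dots,\lambda_n)$ be a symmetry of $f$ of finite order, acting on forms by pullback. We declare the $dz_I\wedge d\bar z_J$ orthonormal and use the measure $dV=\prod_j\frac{i}{2\pi}dz_j\wedge d\bar z_j$. Let $\Delta_f$ be the Laplacian of $\dbar_f=\dbar+df\wedge$, and let $N$ be the degree minus $n$. Harmonic forms have degree $n$, and the torsion zeta function is
\begin{equation}
\zeta_g(s)=\frac1{\Gamma(s)}\int_0^\infty t^{s-1}\Theta_g(t)\,dt,\qquad \Theta_g(t)=\frac12\tr_s\big(gN^2e^{-t\Delta_f}\big).
\end{equation}

The number $\zeta'_g(0)$ is the Landau--Ginzburg counterpart of the genus one amplitude of \cite{BCOV}. H. Fan and H. Fang \cite{FF} introduced it for $g=1$, assuming $\max q_j-\min q_j<\frac13$, and X. Tang \cite{Ta} studied its anomaly equation. Recently X. Tang and J. Yan \cite{TY2} treated homogeneous $f$ of degree $n\ge4$. They proved that a modification of the $\mathbb Z_n$-invariant part of the torsion is the BCOV invariant of $\{f=0\}\subset\PP^{n-1}$, up to an undetermined constant. As far as we know, exact values have been accessible only when the variables separate.

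In this paper we compute the torsion exactly, for every $f$ and $g$. Order the coordinates so that the fixed space of $g$ is $\C^m\times\{0\}$. Write $f_j=\partial f/\partial z_j$ and $|\nabla f|^2=\sum|f_j|^2$, and put
\begin{gather*}
\rho=\sum_jq_j|z_j|^2,\qquad L(s,\lambda)=\sum_{k\ge1}\frac{\lambda^k}{k^s},\qquad
\chi_g(x)=\prod_{j=1}^n\frac{e^{-x/2}-\lambda_je^{(1/2-q_j)x}}{1-\lambda_je^{-q_jx}},\\
M_g(t)=(-1)^mt^{m-1}\int_{\C^m}\rho\,\big|\det(\partial_jf_k)_{j,k\le m}\big|^2e^{-t|\nabla f|^2}\,dV .
\end{gather*}
We first show that the classical integral $M_g$ is the only counterterm needed, whatever the weights.

\begin{theorem}\label{thm:zeta}
The function $\tilde\zeta_g(s)=\zeta_g(s)+\frac{s}{\Gamma(s)}\int_0^1t^{s-1}M_g(t)\,dt$ extends holomorphically to a half-plane containing $0$, and $\tilde\zeta_g(0)=-\chi_g(0)\sum_jL(-1,\lambda_j)$.
\end{theorem}

We define the analytic torsion by $\log T_g(f)=-\tilde\zeta_g'(0)$. If $f$ is homogeneous of degree $d$, then $M_g(t)=M_g(1)t^{-d/(d-1)}$. The added term is then $O(s^2)$, so $\log T_g(f)=-\zeta'_g(0)$. Up to the normalization of the metric, this is the torsion of \cite{FF,TY2}.

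The algebraic side is the Koszul complex $K$ of polynomial holomorphic forms, with differential $df\wedge$. Its cohomology $\Omega_f$ lies in degree $n$, and its dimension is the Milnor number $\mu$. Give $z_j$ and $dz_j$ the weight $q_j$, and give a $p$-form of weight $\alpha$ the \emph{charge} $r=\alpha-p+n/2$. Then $K$ is a sum of finite-dimensional complexes $K_\nu$, indexed by the \emph{sectors} $\nu=(r,\lambda)$, where $\lambda$ is the eigenvalue of $g$. The monomial bases define, up to sign, an element
\[
\sigma_\nu\in\bigotimes_p(\det K^p_\nu)^{(-1)^p}\cong(\det\Omega_{f,\nu})^{(-1)^n}.
\]
Harmonic forms give it a norm $\|\sigma_\nu\|$, the Reidemeister torsion of $K_\nu$. The series
\begin{equation}
\K_g(x)=\sum_{\nu=(r,\lambda)}\lambda e^{-rx}\log\|\sigma_\nu\|^2
\end{equation}
turns out to be meromorphic, with at most a simple pole at $0$. With $C_g$ the constant that cancels the pole, we define the \emph{Koszul torsion} by
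\begin{equation}
\log\tau_g(f)=-\Re\frac{d}{dx}\Big|_{x=0}\Big(\K_g(x)-C_g\frac{\chi_g(x)}x\Big).
\end{equation}
Our main result is the following.

\begin{theorem}\label{thm:main}
For all $f$ and $g$ as above,
\begin{equation}\label{eq:main}
\log T_g(f)=\log\tau_g(f)+2\Re\sum_{j=1}^n\Big(q_j\chi_g(0)L'(-1,\lambda_j)-\chi_g'(0)L'(0,\lambda_j)\Big).
\end{equation}
In particular, with $\zeta$ the Riemann zeta function,
\[
\log T_1(f)=\log\tau_1(f)+2(-1)^n\mu\,\zeta'(-1)\sum_jq_j .
\]
\end{theorem}

By Lemma \ref{lem:rational}, $\log\tau_g(f)$ is a finite linear combination of the numbers $\log\|\sigma_\nu\|$. The next theorem removes the harmonic forms from it. For polynomial $n$-forms $\omega=\phi\,dz$ and $\omega'=\phi'dz$, consider the oscillatory integral
\[
I(\omega,\omega')=\int_{\C^n}e^{f-\bar f}\phi\,\overline{\phi'}\,dV .
\]

\begin{theorem}\label{thm:periods}
Choose monomial forms $\omega_i$ giving a basis of $\Omega_f$. Let $D_{r,\lambda}$ be the determinant of $(I(\omega_i,\omega_j))$, taken over the $\omega_i$ in the sectors $(r,\lambda),(r-1,\lambda),\dots$. Then the $L^2$ Gram determinant of the basis of $\Omega_{f,(r,\lambda)}$ is $D_{r,\lambda}/D_{r-1,\lambda}$.
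\end{theorem}

Formulas of this kind go back to S. Cecotti and C. Vafa \cite{CV}; see \cite{TY1} for the Calabi--Yau case. For homogeneous polynomials, the tail of $\K_1$ is given by the resultant.

\begin{corollary}\label{cor:hom}
Let $f$ be homogeneous of degree $d$. Put $l=n(d-2)/2$ and $V_k=\|\sigma_{(k/d-n/2,1)}\|^{2(-1)^n}$, with $g=1$. Then
\begin{align*}
(-1)^n\log T_1(f)={}&\sum_{k=n}^{n(d-1)}\Big(\frac kd-\frac n2\Big)\log V_k+\frac{2n(d-1)^n}{d}\zeta'(-1)\\
&+\frac{6l^2+6l+1-dl}{12d}\log|\Res(f_1,\dots,f_n)|^2 .
\end{align*}
\end{corollary}

Finally, we recover the theorem of \cite{TY2} and extend it to weighted hypersurfaces. The torsions of the twisted sectors now have to be included.

\begin{theorem}\label{thm:CY}
Let $n\ge3$ and $q_j=w_j/d$, where the $w_j$ are pairwise coprime divisors of $d=\sum w_j$. Let $X_f\subset\PP(w_1,\dots,w_n)$ be the smooth Calabi--Yau hypersurface defined by $f$, with Poincar\'e residue volume form $\eta_f$ and BCOV invariant $\tau_{\rm BCOV}(X_f)$ \cite{FLY,EFM}. Let the group $\mu_d$ of $d$-th roots of unity act with weights $w_j$. Then
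\[
\frac1d\sum_{g,g'\in\mu_d}\log T_g(f|_{\operatorname{Fix}g'})+\frac{\chi(X_f)}{12}\log\|\eta_f\|^2_{L^2}=\log\tau_{\rm BCOV}(X_f)+C,
\]
where terms with $\operatorname{Fix}g'=0$ are zero, and $C$ depends only on the weights.
\end{theorem}

This covers the three simple elliptic singularities and the threefolds of degrees $6$, $8$ and $10$. We do not evaluate this last constant $C$.

The proof of Theorem \ref{thm:main} integrates a closed $1$-form on a space of metrics, as in \cite{BL,BB,DL}. We switch on a constant magnetic field and then switch off $f$. In this adiabatic limit the small eigenspaces become the Koszul complex. There are two difficulties.

First, the limiting kernel is infinite-dimensional. We therefore weight the sectors by $e^{-rx}$ and couple the magnetic field to $x$, in the manner of the infinitesimal equivariant torsion of J.-M. Bismut and S. Goette \cite{BG}. The torsion $T_g(f)$ is a derivative at $x=0$. The local terms that depend on $f$ are all multiples of $\chi_g(x)/x$, so regularity at $x=0$ determines their sum. What remains is a harmonic oscillator computation. It produces the first terms of the $R$-genus, as in Bismut's work \cite{B90,B94}.

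Second, for unequal weights the limit $t\to0$ cannot be rescaled to a semiclassical limit, and pointwise bounds on the heat kernel lose too much. We write each error term as a product of Jacobians of polynomial maps and bound its integral by B\'ezout's theorem. Brownian bridges are used here as in \cite{B84}, and as in \cite{TY2} for homogeneous $f$.

Section \ref{sec:prel} contains preliminaries, and section \ref{sec:quillen} constructs the $1$-form. Section \ref{sec:inter} states four intermediate results, from which section \ref{sec:main} deduces Theorems \ref{thm:zeta} and \ref{thm:main}. These four results are proved in sections \ref{sec:local} and \ref{sec:adiabatic}. Section \ref{sec:appl} proves the remaining statements.

\section{Preliminaries}\label{sec:prel}

\subsection{Growth of the potential}
Throughout, $\delta=\min q_j$.

\begin{lemma}\label{lem:growth}
We have $|z|^2\le C(1+|\nabla f|^2)$, and $|\partial^\alpha f|\le C(1+|\nabla f|^2)^{1-\delta}$ for $|\alpha|\ge2$.
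\end{lemma}

\begin{proof}
Put $[z]=\sum|z_j|^{1/q_j}$. The function $\sum|f_j|^{1/(1-q_j)}$ has the same homogeneity and vanishes only at $0$, so it is comparable to $[z]$. Since $1-q_j\ge\frac12$, we get $[z]\le C(1+|\nabla f|^2)$. Moreover $|z|^2\le C(1+[z])$, and $\partial^\alpha f$ has weight at most $1-\delta$.
\end{proof}

\subsection{A family of Witten Laplacians}
Let $e_j=dz_j\wedge$ and $\bar e_j=d\bar z_j\wedge$. Put
\[
P_j=e_je_j^*-\tfrac12,\quad \bar P_j=\bar e_j\bar e_j^*-\tfrac12,\quad P=\sum P_j,\quad \bar P=\sum\bar P_j,\quad \ell_j=z_j\partial_j-\bar z_j\dbar_j .
\]
Thus $N=P+\bar P$. The charge extends to all forms as the operator
\[
Q=\sum_j\big(q_j\ell_j-q_j\bar P_j-(1-q_j)P_j\big).
\]
The joint eigenspaces of $Q$ and $g$ in $L^2$ are again called sectors, and $\tr_\nu$ is the supertrace on the sector $\nu$.

For $a>0$, $b\in(0,\infty)^n$ and $c\ge0$, consider the metric
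\[
h=h(a,b,c)=a^{\bar P}\prod_jb_j^{P_j}\,e^{-c\rho}.
\]
A scalar $b$ stands for $(b,\dots,b)$. Put $S_j=\sqrt{b_j}\,f_j$. The operator $d_h=h^{1/2}\dbar_fh^{-1/2}$ and its Laplacian are
\begin{align}
d_h&=\sqrt a\sum_j\bar e_j\Big(\dbar_j+\frac{cq_j}2z_j\Big)+\sum_jS_je_j,\notag\\
\Delta_h&=a\sum_j\Big(-\partial_j\dbar_j+\frac{c^2q_j^2}4|z_j|^2-\frac{cq_j}2\ell_j+cq_j\bar P_j\Big)+|S|^2+\sqrt a\,B,\label{eq:Lap}
\end{align}
where $B=\sum_{j,k}(\partial_jS_k\,e_k\bar e_j^*+\overline{\partial_jS_k}\,\bar e_je_k^*)$. Both commute with $Q$ and $g$. For $(a,b,c)=(t,t,0)$ we have $h=t^N$ and $\Delta_h=t\Delta_f$.

By Lemma \ref{lem:growth}, $\Delta_h$ is the Laplacian of a constant magnetic field plus a Hermitian polynomial potential, which is comparable to $|\nabla f|^2$ at infinity. We use the standard properties of such operators. They are essentially self-adjoint with compact resolvent, and their form domain does not depend on the parameters. Energy estimates with the weights $(1+|z|^2)^k$ show that the common domain of their powers is the Schwartz space $\mathcal S$. Hence the heat operators and the projection $\Pi_h$ onto the kernel have Schwartz kernels, and the Green operator preserves $\mathcal S$. Duhamel's formula and the cyclicity of the supertrace may therefore be used with polynomial differential operators inserted. Since $|\langle\ell_ju,u\rangle|\le C\|zu\|\|\nabla u\|$, we also have, locally uniformly in $h$,
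\begin{equation}\label{eq:Qbound}
\pm Q\le C(\Delta_h+1).
\end{equation}

The following is known for $\Delta_f$ \cite{KL,Fan}.

\begin{proposition}\label{prop:hodge}
The map $\omega\mapsto\Pi_hh^{1/2}\omega$ induces an isomorphism $\Omega_f\cong\ker\Delta_h$.
\end{proposition}

\begin{proof}
Away from $0$, let $Y=\sum\bar f_j\partial_j/|\nabla f|^2$. The anticommutator $\{\dbar_f,\iota_Y\}=1+\{\dbar,\iota_Y\}$ is a unipotent bundle map commuting with $\dbar_f$. Let $\vartheta$ be a smooth function equal to $0$ near $0$ and to $1$ near infinity, and put $\mathcal B=\vartheta\,\iota_Y(1+\{\dbar,\iota_Y\})^{-1}$. Then $\{\dbar_f,\mathcal B\}=1$ outside a compact set, and all derivatives of $\mathcal B$ have polynomial growth.

So the compactly supported forms, the space $h^{-1/2}\mathcal S$, and the space of all smooth forms have the same $\dbar_f$-cohomology. The second gives $\ker\Delta_h$. The third gives $\Omega_f$, by the Dolbeault lemma. Finally, a polynomial $n$-form $\omega$ differs from a compactly supported closed form by $\dbar_f\mathcal B\omega$, which is killed by $\Pi_hh^{1/2}$.
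\end{proof}

We write $\|\sigma_\nu\|_h$ for the resulting norm. For $h=t^N$ it equals $\|\sigma_\nu\|$.

Complex conjugation of forms commutes with $g$. As the Hessian is symmetric, it also commutes with $\Delta_h$ when $b$ is scalar and $c=0$. It acts by
\begin{equation}\label{eq:conj}
P_j\leftrightarrow\bar P_j,\qquad \ell_j\mapsto-\ell_j,\qquad Q\mapsto-Q-N .
\end{equation}

\subsection{The Koszul complex}
Counting monomials shows that, for $x>0$, $\chi_g(x)$ is the supertrace of $ge^{-xQ}$ on $K$, hence on $\Omega_f$.

\begin{lemma}\label{lem:rational}
The series $\K_g(x)$ converges absolutely for $x>0$. Its product with $\prod_j(1-\lambda_je^{-q_jx})$ is a finite sum, over a range of charges depending only on the weights.
\end{lemma}

\begin{proof}
For $J\subset\{1,\dots,n\}$ put $K^J=K/\sum_{i\in J}z_iK$. For $j\notin J$ we have an exact sequence
\[
0\to K^J_{(r-q_j,\lambda/\lambda_j)}\xrightarrow{\,z_j\,}K^J_{(r,\lambda)}\to K^{J\cup\{j\}}_{(r,\lambda)}\to0,
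\]
compatible with the monomial bases. The charges of $\Omega_f$ are determined by $\chi_1$. By induction on $J$, all these complexes are acyclic once $r$ exceeds a bound depending only on the weights. Their torsions are then multiplicative. Thus multiplying the series for $K^J$ by $1-\lambda_je^{-q_jx}$ gives the series for $K^{J\cup\{j\}}$, up to finitely many terms. Since $K^{\{1,\dots,n\}}$ is finite-dimensional, the second assertion follows. The same recursion shows that $\log\|\sigma_\nu\|$ grows at most polynomially in $r$.
\end{proof}

\section{Truncated Quillen metrics}\label{sec:quillen}

For each sector define
\begin{equation}
\Lambda_\nu(h)=\log\|\sigma_\nu\|_h^2-\int_1^\infty\tr_\nu\big(Ne^{-t\Delta_h}\big)\frac{dt}t .
\end{equation}
The integral converges because $N$ vanishes on $\ker\Delta_h$. The usual variation formula \cite{RS,BGS} takes the following form.

\begin{proposition}\label{prop:var}
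$\displaystyle d\Lambda_\nu=\tr_\nu\Big[\Big(\bar P\,\frac{da}a+\sum_jP_j\frac{db_j}{b_j}-\rho\,dc\Big)e^{-\Delta_h}\Big]$.
\end{proposition}

\begin{proof}
Along a path of metrics put $X=h^{-1}\dot h$, so that $\dot d_h=\frac12[X,d_h]$ and $\dot d_h^*=-\frac12[X,d_h^*]$. Using $[N,d_h]=d_h$ and cyclicity, we get
\[
\tr_\nu(N\dot\Delta_he^{-t\Delta_h})=\tr_\nu(X\Delta_he^{-t\Delta_h}).
\]
Hence the derivative of the integral in $\Lambda_\nu$ is $\tr_\nu(X\Pi_h)-\tr_\nu(Xe^{-\Delta_h})$.

For a compactly supported closed form $\omega$, write $h^{1/2}\omega=\phi+d_h\eta$ with $\phi$ harmonic and $\eta\in\mathcal S$. Since $\dim\ker\Delta_h$ is constant, $\phi$ and $\eta$ can be taken smooth in $h$. Then $\dot\phi=\frac12X\phi+d_h(\frac12X\eta-\dot\eta)$. So the derivative of $\log\|\sigma_\nu\|_h^2$ is $\tr_\nu(X\Pi_h)$.
\end{proof}

From now on we set $c=x/a+v$, with $x,v\ge0$. By \eqref{eq:Lap}, $\Delta_h+xQ$ is the operator
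\begin{equation}\label{eq:H}
H=\sum_j\Big(-a\partial_j\dbar_j+\frac{\kappa_j}2\ell_j+\frac{\kappa_j^2}{4a}|z_j|^2\Big)+W+av\sum_jq_j\bar P_j-\sum_j\theta_jP_j+\sqrt a\,B,
\end{equation}
where
\[
\kappa_j=q_j(x-av),\qquad W=|S|^2+xv\sum_jq_j^2|z_j|^2,\qquad \theta_j=\theta_j^0:=(1-q_j)x .
\]
The first sum in \eqref{eq:H} is again a magnetic Laplacian, so $e^{-H}$ has a Schwartz kernel. Put
\[
Z(X)=\tr_s(gXe^{-H}).
\]
We shall sometimes treat $\theta\in\R^n$ as a free parameter in \eqref{eq:H}; then $Z(P_j)=\partial_{\theta_j}Z(1)$. For $\theta=\theta^0$, the McKean--Singer formula in each sector gives
\begin{equation}\label{eq:MS}
Z(1)=\chi_g(x).
\end{equation}

Our basic function is
\[
U(a,b,v;x)=\sum_{\nu}\lambda e^{-rx}\Big(\Lambda_\nu\big(h(a,b,x/a+v)\big)-\log\|\sigma_\nu\|^2\Big).
\]
For fixed $t$ and small $x\ge0$, Proposition \ref{prop:var} gives
\begin{equation}\label{eq:Ut}
U(t,t,0;x)=-\int_t^\infty\tr_s\big(gNe^{-xQ-u\Delta_f}\big)\frac{du}u-\int_0^{x/t}\tr_s\big(g\rho\,e^{-xQ-\Delta_{h(t,t,c)}}\big)\,dc .
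\end{equation}
By \eqref{eq:Qbound}, the sum over sectors converges absolutely here and is smooth in $x$. Fix $x_0>0$ so that this holds on $[0,x_0]$ for $t=1$. For $X=\bar P,P_j,\rho$, the sum $\sum_\nu e^{-rx}|\tr_\nu(Xe^{-\Delta_h})|$ is at most the trace norm of $Xe^{-H}$. Hence $U$ converges absolutely for all $(a,b,v)$ and all $x\in[0,x_0]$. It is smooth, and at fixed $x$
\begin{equation}\label{eq:dU}
dU=\big(Z(a\bar P)+xZ(\rho)\big)\frac{da}{a^2}+\sum_jZ(P_j)\frac{db_j}{b_j}-Z(\rho)\,dv .
\end{equation}

By \eqref{eq:conj}, $\Re\tr_s(gQNe^{-u\Delta_f})=-\Theta_g(u)$. Differentiating \eqref{eq:Ut} therefore gives
\begin{equation}\label{eq:link}
\Re\,\partial_xU(t,t,0;0)=-\int_t^\infty\Theta_g(u)\frac{du}u-\frac1t\tr_s\big(g\rho\,e^{-t\Delta_f}\big).
\end{equation}

\section{Several intermediate results}\label{sec:inter}

For $j>m$, the derivative $f_j$ vanishes on $\C^m$. So $f|_{\C^m}$ has an isolated critical point. Its Milnor number is $\mu_g=\prod_{j\le m}(1/q_j-1)$, and $\chi_g(0)=(-1)^m\mu_g\neq0$. Let $\epsilon_\lambda$ be $1$ if $\lambda=1$ and $0$ otherwise. Put
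\begin{gather*}
G_\lambda(y)=\frac1{\lambda e^y-1}-\frac{\epsilon_\lambda}y=L(0,\bar\lambda)-L(-1,\lambda)\,y+O(y^2),\\
\Phi(\theta)=\prod_{j\le m}\frac{2\sinh(\theta_j/2)}{\theta_j}\prod_{j>m}\big(e^{-\theta_j/2}-\lambda_je^{\theta_j/2}\big).
\end{gather*}
The number $L(-1,\lambda)$ is real, and direct differentiation gives
\begin{equation}\label{eq:Phi}
\partial_{\theta_j}\log\Phi=\tfrac12+G_{\lambda_j}(\theta_j),\qquad \frac{\chi_g'(0)}{\chi_g(0)}=\sum_j\big(\tfrac12+G_{\lambda_j}(0)\big)\in i\R .
\end{equation}
We switch off the potential along the path $b(\beta)=(\beta^{1-q_1},\dots,\beta^{1-q_n})$, $0\le\beta\le1$, and we put $P_*=\sum(1-q_j)P_j$.

The first two theorems are local index theorems.

\begin{theorem}\label{thm:local}
Let $X$ be one of $1$, $\rho$, $P_j$, $a\bar P$.
\begin{enumerate}
\item For a fixed scalar $b>0$, $Z(X)$ extends to a smooth function of $\sqrt a\in[0,1]$, $v\ge0$, $x\ge0$ and $\theta$.
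\item For fixed $x>0$, $v=1/x$ and $b=b(\beta)$, $Z(X)$ is smooth in $\sqrt a\in[0,1]$ and $\theta$. It differs from its value at $\beta=0$ by $O(\beta^{1/4})$, uniformly in $a$.
\end{enumerate}
In both cases, for $X=1$ or $\rho$, and with $\varpi=\frac i{2\pi}\partial\dbar\rho$,
\begin{equation}\label{eq:limit}
Z(X)\big|_{a=0}=\frac{\chi_g(x)\Phi(\theta)}{\mu_g\,\Phi(\theta^0)}\int_{\C^m}Xe^{v\varpi-W}\prod_{j\le m}\Big(\theta_j+\frac i{2\pi}dS_j\wedge d\bar S_j\Big).
\end{equation}
\end{theorem}

\begin{theorem}\label{thm:uniform}
Let $v=0$ and let $b$ be scalar. Uniformly for $0<a\le b\le1$ and bounded $(x,\theta)$,
\[
Z(1)=\chi_g(x)\Phi(\theta)/\Phi(\theta^0)+O(a^{\delta/2}).
\]
This estimate may be differentiated any number of times in $x$ and $\theta$.
\end{theorem}

The third theorem evaluates the last term of \eqref{eq:link}.

\begin{theorem}\label{thm:contact}
As $t\to0$,
\[
\frac1t\tr_s\big(g\rho\,e^{-t\Delta_f}\big)=M_g(t)-\chi_g(0)\sum_jq_jL(-1,\lambda_j)+O(t^{\delta/2}).
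\]
\end{theorem}

The fourth describes the adiabatic limit $\beta\to0$. Let $\gamma$ be Euler's constant, and put
\begin{equation}\label{eq:A}
A(x)=\sum_j\big(G_{\lambda_j}(\theta_j^0)-G_{\lambda_j}(-q_jx)\big)=-x\sum_jL(-1,\lambda_j)+O(x^2).
\end{equation}

\begin{theorem}\label{thm:adiabatic}
For $0<x\le x_0$ and $0<a\le1$,
\begin{equation}\label{eq:adiabatic}
U(a,1,1/x;x)+\K_g(x)=\chi_g(x)E(a,x)+\int_0^1\big(Z(P_*)-Z(P_*)|_{\beta=0}\big)\frac{d\beta}\beta,
\end{equation}
where $Z$ is taken at $(a,b(\beta),1/x)$. For fixed $x$, as $a\to0$,
\begin{equation}\label{eq:E}
E(a,x)=\frac{C_0}x+R(x)+\gamma A(x)-\sum_j\big(\tfrac12+G_{\lambda_j}(-q_jx)\big)\log a+o(1).
\end{equation}
Here $C_0$ is a constant and, as $x\to0$,
\begin{equation}\label{eq:R}
R(x)=\sum_j\Big(L'(0,\bar\lambda_j)-L'(0,\lambda_j)+q_jx\big(2\Re L'(-1,\lambda_j)+L(-1,\lambda_j)\big)\Big)+o(x).
\end{equation}
\end{theorem}

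Theorems \ref{thm:local}--\ref{thm:contact} are proved in section \ref{sec:local}, and Theorem \ref{thm:adiabatic} in section \ref{sec:adiabatic}.

\section{Proof of the main theorem}\label{sec:main}

We keep $a=t$ and integrate \eqref{eq:dU} along three segments in the variables $(b,v)$:
\[
(t,0)\longrightarrow(1,0)\longrightarrow(1,1/x)\longrightarrow(0,1/x).
\]

\subsection{The first segment}
By Theorem \ref{thm:uniform} and \eqref{eq:Phi}, we have in $C^1[0,x_0]$
\begin{equation}\label{eq:seg1}
U(t,t,0;x)=U(t,1,0;x)+\chi_g(x)\sum_j\big(\tfrac12+G_{\lambda_j}(\theta^0_j)\big)\log t+O(t^{\delta/4}).
\end{equation}

\subsection{The second and third segments}
Fix $x\in(0,x_0]$. Then
\[
U(a,1,0;x)=U(a,1,1/x;x)+\int_0^{1/x}Z(\rho)\,dv .
\]
Consider the integral in \eqref{eq:limit}. Each of its top degree terms has as many factors $\theta_j$ as factors $v\varpi$. So at $\theta=\theta^0$ it depends on $x$ and $v$ only through $xv$. For the same reason, its derivatives in $\theta_j$ are $1/x$ times functions of $b$ and $xv$.

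By Theorem \ref{thm:local}(1), $\int_0^{1/x}Z(\rho)\,dv$ therefore tends to $C_1\chi_g(x)/x$ as $a\to0$, with $C_1$ independent of $x$. On the third segment, \eqref{eq:MS} and \eqref{eq:limit} give
\[
Z(P_j)\big|_{a=0}=\chi_g(x)\,\partial_{\theta_j}\log\Phi(\theta^0)+\frac{\chi_g(x)}x\,k_j(\beta),
\]
with $k_j$ independent of $x$. The first term does not depend on $\beta$. By Theorem \ref{thm:local}(2) and dominated convergence, the integral in \eqref{eq:adiabatic} tends to $C_2\chi_g(x)/x$, with $C_2$ independent of $x$. Put $C_g=C_0+C_1+C_2$. Theorem \ref{thm:adiabatic} now gives
\begin{multline}\label{eq:seg23}
U(a,1,0;x)=-\K_g(x)+C_g\frac{\chi_g(x)}x\\
+\chi_g(x)\Big(R(x)+\gamma A(x)-\sum_j\big(\tfrac12+G_{\lambda_j}(-q_jx)\big)\log a\Big)+o(1).
\end{multline}

\subsection{Matching the divergences}
So far \eqref{eq:seg23} holds only for each fixed $x>0$. However, by \eqref{eq:dU} and Theorem \ref{thm:local}(1), $a^2\partial_aU(a,1,0;x)$ is smooth in $(\sqrt a,x)\in[0,1]\times[0,x_0]$. Hence, in $C^1[0,x_0]$,
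\[
U(a,1,0;x)=u_2(x)a^{-1}+u_1(x)a^{-1/2}+u(x)\log a+u_0(x)+O(\sqrt a),
\]
with smooth coefficients. Comparison with \eqref{eq:seg23} identifies these coefficients, and shows that the error in \eqref{eq:seg23} is $O(\sqrt a)$ in $C^1[0,x_0]$. Since $u_0$ is bounded, $\K_g-C_g\chi_g/x$ is bounded as $x\to0^+$. It is meromorphic by Lemma \ref{lem:rational}, so it is regular at $0$. This justifies the definition of $\tau_g(f)$.

Combining this with \eqref{eq:seg1}, we obtain in $C^1[0,x_0]$
\[
U(t,t,0;x)=-\Big(\K_g(x)-C_g\frac{\chi_g(x)}x\Big)+\chi_g(x)\big(R(x)+A(x)(\log t+\gamma)\big)+O(t^{\delta/4}).
\]
Take the real part of the derivative at $x=0$. On the left use \eqref{eq:link} and Theorem \ref{thm:contact}. On the right use \eqref{eq:A}, \eqref{eq:R} and $\chi_g'(0)\in i\R$. The term $\chi_g(0)\sum q_jL(-1,\lambda_j)$ appears on both sides and cancels. Let $\mathcal T$ be the right side of \eqref{eq:main}, and let $c_g=-\chi_g(0)\sum L(-1,\lambda_j)$. We find
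\[
\Psi(t):=\int_t^\infty\Theta_g(u)\frac{du}u=-M_g(t)-c_g(\log t+\gamma)-\mathcal T+O(t^{\delta/4}).
\]

For large $\Re s$ we have $\Gamma(s)\zeta_g(s)=s\int_0^\infty t^{s-1}\Psi(t)\,dt$. Thus $\tilde\zeta_g$ extends holomorphically to $\Re s>-\delta/4$, and
\[
\tilde\zeta_g(s)=\frac s{\Gamma(s)}\Big(\frac{c_g}{s^2}-\frac{\gamma c_g+\mathcal T}s+O(1)\Big)=c_g-\mathcal Ts+O(s^2).
\]
This proves Theorems \ref{thm:zeta} and \ref{thm:main}. \qed

\section{Local index theorems and small time behavior}\label{sec:local}

We use the Feynman--Kac--It\^o formula \cite{Si}, with a time-ordered exponential for the matrix potential. The heat kernel of $-a\sum\partial_j\dbar_j$ at time $1$ is $a^{-n}e^{-|z-z'|^2/a}$. To compute $Z(X)$, we use Brownian bridges from $(z,\sqrt a\,gy)$ to $(z,\sqrt a\,y)$, with $z\in\C^m$ and $y\in\C^{n-m}$. Write such a bridge as $z+\sqrt a\,w(u)$, $0\le u\le1$. Then
\begin{equation}\label{eq:FK}
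Z(X)=a^{-m}\int_{\C^m}\int e^{i\sum\kappa_j\mathcal A_j(w)}\,\tr_s(gX\,\mathcal U)\,d\mathbf P(w)\,dV(z).
\end{equation}
Here $\mathbf P$ is the product of $e^{-|gy-y|^2}dV(y)$ and the law of the bridge for $a=1$. It is a finite Gaussian measure, independent of all parameters. The variable $\mathcal A_j$ is a fixed multiple of $\operatorname{Im}\int\bar w_j\,dw_j$. The point $z$ drops out of the phase because $w_j$ is a closed path for $j\le m$. The matrix $\mathcal U$ is the ordered exponential, along the bridge, of
\[
-W-av\sum q_j\bar P_j+\sum\theta_jP_j-\sqrt a\,B,
\]
and $X$ is evaluated at the initial point. The variables $\mathcal A_j$ have moments of all orders, and $\|w\|=\sup|w|$ has Gaussian tails.

We need the cancellation underlying Getzler's rescaling \cite{Ge}. Call $\bar e_j$ and $\bar e_j^*$ \emph{tangential} if $j\le m$. On the exterior algebra of $d\bar z_1,\dots,d\bar z_m$, where $g$ acts trivially, a normally ordered product
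\[
\Big(\sum_j\alpha_{1j}\bar e_j\Big)\cdots\Big(\sum_j\alpha_{pj}\bar e_j\Big)\Big(\sum_j\alpha'_{1j}\bar e_j^*\Big)\cdots\Big(\sum_j\alpha'_{p'j}\bar e^*_j\Big)
\]
has supertrace $0$ unless $p=p'=m$. In that case its supertrace is $\pm\det\alpha\det\alpha'$.

\subsection{A fixed potential: Proof of Theorem \ref{thm:local}}\label{sub:local}
In both cases $W\ge C^{-1}|z|^2-C$ and $\|B\|\le\frac12W+C$. In case (2) the second bound is uniform in $\beta$ by Lemma \ref{lem:growth}, because
\[
S_j(z)=f_j(\beta^{q_1/2}z_1,\dots,\beta^{q_n/2}z_n).
\]
Hence every derivative of the integrand of \eqref{eq:FK} in $\sqrt a,v,x,\theta$ is bounded by a polynomial in $|z|,\|w\|,|\mathcal A_j|$ times
\begin{equation}\label{eq:dom}
\exp\Big(-\frac12\int_0^1W(z+\sqrt a\,w)\,du\Big)\le C_k(1+\|w\|)^k(1+|z|)^{-k},
\end{equation}
where $k$ is arbitrary. In case (2), one more derivative in $\beta$ costs a further factor $C\beta^{-3/4}$, since $\frac d{d\beta}\sqrt{b_j}\le\beta^{-3/4}$.

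Thus $a^mZ(X)$ is smooth in $\sqrt a$. Every $\bar e_j$ or $\bar e_j^*$ in $X\mathcal U$ carries a factor $\sqrt a$, and at least $2m$ of them are needed. So $a^mZ(X)$ vanishes to order $2m$ at $\sqrt a=0$. Taylor's formula gives (1) and (2).

At $a=0$ only the terms with exactly $2m$ factors survive, all of them tangential and evaluated at $z$. We may then replace $\sqrt a\,\bar e_j^*$ and $\sqrt a\,\bar e_j$ by Grassmann variables $\psi_j$ and $\bar\psi_j$, and take the coefficient of $\prod_{j\le m}\psi_j\bar\psi_j$. The exponent becomes
\[
-W+v\sum_{j\le m}q_j\psi_j\bar\psi_j+\sum_k\big(\theta_kP_k-e_k\eta_k-\bar\eta_ke_k^*\big),\qquad \eta_k=\sum_{j\le m}\partial_jS_k\,\psi_j .
\]
For $k>m$ we have $\eta_k=0$, and the supertrace over $dz_k$ is $e^{-\theta_k/2}-\lambda_ke^{\theta_k/2}$. For $k\le m$, Duhamel's formula gives
\[
e^{-\theta_k/2}-e^{\theta_k/2}-\eta_k\bar\eta_k\int_0^1e^{\theta_k(1/2-u)}du=-\frac{2\sinh(\theta_k/2)}{\theta_k}\,(\theta_k+\eta_k\bar\eta_k).
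\]
This proves \eqref{eq:limit} up to a factor depending only on $x$. To determine it, take $v=0$ and $\theta=\theta^0$. For $X=1$ the integral in \eqref{eq:limit} is then the degree $\mu_g$ of the gradient map of $f|_{\C^m}$, and \eqref{eq:MS} gives the factor. \qed

\subsection{A uniform estimate: Proof of Theorem \ref{thm:uniform}}
We use the following fact. Suppose $p:\C^m\to\C^m$ has polynomial components of degree at most $d$, and $|p_i|\le R_i$ on a measurable set $D$. Then
\begin{equation}\label{eq:bezout}
\int_D|\det\partial p|^2\,dV\le d^m\prod_iR_i^2 .
\end{equation}
This follows from the area formula, because by B\'ezout's theorem a point has at most $d^m$ nondegenerate preimages.

For $a\le b\le1$ and $|\alpha|\ge1$, Lemma \ref{lem:growth} gives
\begin{equation}\label{eq:small}
\sqrt a\,|\partial^\alpha S|\le Ca^{1/2}b^{\delta-1/2}(1+|S|^2)^{1-\delta}\le Ca^\delta(1+|S|^2)^{1-\delta}.
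\end{equation}
In particular $\|\mathcal U\|\le C\exp(-\frac12\int|S|^2du)$. Also $|S|^2\ge a(C^{-1}|z|^2-1)$. So for every $w$, the integral of $\exp(-\frac14\int|S|^2du)$ over $\C^m$ is $O(a^{-m})$.

Put $\varepsilon=\delta/(4m+8)$; we may assume that $a$ is small. Taylor expansion of the polynomial $S$ and \eqref{eq:small} show that
\begin{equation}\label{eq:osc}
|S(z')-S(z'')|\le Ca^{\delta-3\varepsilon}\quad\text{if }|S(z')|\le a^{-\varepsilon}\text{ and }|z'-z''|\le a^{1/2-\varepsilon}.
\end{equation}
The paths with $\|w\|>a^{-\varepsilon}$ contribute $O(a^\infty)$ to \eqref{eq:FK}. If $\|w\|\le a^{-\varepsilon}$ and $|S(z)|>a^{-\varepsilon}$, then \eqref{eq:osc} forces $|S|\ge a^{-\varepsilon}/2$ along the whole bridge. This part is also $O(a^\infty)$. We may therefore restrict to
\[
\|w\|\le a^{-\varepsilon},\qquad z\in D=\{z\in\C^m:|S(z)|\le a^{-\varepsilon}\}.
\]
The volume of $D$ is $O(a^{-2m})$. Along the bridges, $|S|\le2a^{-\varepsilon}$ and $\|\sqrt aB\|\le Ca^{\delta-2\varepsilon}$.

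Expand $\mathcal U$ in powers of $\sqrt aB$. For $l_0$ large and fixed, the terms of order at least $l_0$ contribute $O(a)$ in total. In a term of order $l<l_0$, put the tangential operators in normal order. The supertrace vanishes if $l<2m$. Otherwise it is a time integral of a finite sum of products of three factors: a bounded smooth function of $\theta$ times $e^{-\int|S|^2du}$, a product of $l-2m$ coefficients of $\sqrt aB$, and $a^mJ\overline{J'}$. Here $J$ and $J'$ have the form
\[
\det\big(\partial_jS_{k_i}(z+\sqrt a\,w(u_i))\big)_{i,j\le m}.
\]
For fixed $w$ and $u_i$, this is the Jacobian of a polynomial map of $z$ whose components are bounded by $2a^{-\varepsilon}$ on $D$. By \eqref{eq:bezout}, its norm in $L^2(D)$ is $O(a^{-m\varepsilon})$. So the terms with $l>2m$ contribute $O(a^{\delta-(2m+2)\varepsilon})$.

For $l=2m$, replace $w(u_i)$ by $0$ in one row at a time. Each difference is again a Jacobian, and by \eqref{eq:osc} one component of the corresponding map is $O(a^{\delta-3\varepsilon})$. Replace also $\int|S|^2du$ by $|S(z)|^2$, from which it differs by $O(a^{\delta-4\varepsilon})$. By \eqref{eq:bezout}, the total error is $O(a^{\delta-(2m+4)\varepsilon})=O(a^{\delta/2})$.

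What remains is the integrand found in section \ref{sub:local} for $a=0$. Removing the restrictions on $w$ and $z$ costs $O(a^\infty)$, and \eqref{eq:limit} gives the stated value. Derivatives in $x$ insert powers of the $\mathcal A_j$, and derivatives in $\theta$ insert the bounded operators $P_j$. Neither affects the argument. \qed

\subsection{The counterterm: Proof of Theorem \ref{thm:contact}}
Fix the scalar $b=t$, and let $\mathfrak m(a)=\tr_s(g\rho\,e^{-\Delta})$ with $\Delta=\Delta_{h(a,t,0)}$. This is a real number. The $1$-form in Proposition \ref{prop:var} is closed, so $a\,\mathfrak m'(a)=-\partial_c\tr_s(g\bar Pe^{-\Delta_h})|_{c=0}$. Duhamel's formula and then \eqref{eq:conj} give
\begin{align*}
\mathfrak m'(a)&=\int_0^1\tr_s\Big(g\bar Pe^{-u\Delta}\sum_jq_j\big(\bar P_j-\tfrac12\ell_j\big)e^{-(1-u)\Delta}\Big)du\\
&=\int_0^1\tr_s\Big(gPe^{-u\Delta}\sum_jq_j\big(P_j+\tfrac12\ell_j\big)e^{-(1-u)\Delta}\Big)du
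=\mathcal D\sum_k\partial_{\theta_k}Z(1)\Big|_{v=x=\theta=0},
\end{align*}
where $\mathcal D=\sum q_j\partial_{\theta_j}-\partial_x$. By \eqref{eq:Phi}, $\mathcal D$ annihilates $\chi_g(x)\Phi(\theta)/\Phi(\theta^0)$ at $x=\theta=0$. So for $a\le t$, Theorem \ref{thm:uniform} gives
\[
\mathfrak m'(a)=\chi_g(0)\sum_jq_jG'_{\lambda_j}(0)+O(a^{\delta/2})=-\chi_g(0)\sum_jq_jL(-1,\lambda_j)+O(a^{\delta/2}).
\]
By \eqref{eq:limit}, $\mathfrak m(0)=tM_g(t)$. Integrating from $0$ to $t$ proves the theorem. \qed

\section{The adiabatic limit: Proof of Theorem \ref{thm:adiabatic}}\label{sec:adiabatic}

\subsection{Small eigenvalues}
Fix $a$ and $x$, and put $v=1/x$. Write $\Delta_\beta$ and $H_\beta$ for the operators at $b=b(\beta)$. The operator $\Delta_0$ has discrete spectrum in each sector. Its kernel there is the image of $K_\nu$ under
\[
\omega\longmapsto a^{-n/4}e^{-c\rho/2}\omega .
\]
Let $\|\cdot\|_0$ be the norm that this embedding induces on $\det K_\nu$, and let $\Pi_0$ be the projection onto the kernel. Put
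\[
\Lambda_\nu^0=\log\|\sigma_\nu\|_0^2-\int_1^\infty\tr_\nu\big(Ne^{-t\Delta_0}(1-\Pi_0)\big)\frac{dt}t+\gamma\tr_s(N|K_\nu).
\]

Apply the Feynman--Kac--It\^o formula off the diagonal, with the bounds of section \ref{sub:local}. It shows that $e^{-H_\beta/2}$ and its derivative in $\beta$ have Hilbert--Schmidt norms $O(1)$ and $O(\beta^{-3/4})$. Hence, in trace norm,
\begin{equation}\label{eq:trace}
\|e^{-H_\beta}-e^{-H_0}\|_1\le C\beta^{1/4}.
\end{equation}

Fix a sector. By \eqref{eq:trace}, the eigenvalues of $\Delta_\beta$ that tend to $0$ span a subcomplex $F_\beta$ whose projection tends to $\Pi_0$. The contribution of the other eigenvalues to the integral in $\Lambda_\nu$ tends to the integral in $\Lambda^0_\nu$.

On $K_\nu$ we have $h^{1/2}=a^{-n/4}e^{-c\rho/2}\beta^{P_*/2}$. For small $\beta$, this map followed by the projection is an isomorphism of complexes $K_\nu\to F_\beta$. On cohomology it is the map of Proposition \ref{prop:hodge}. We compute the norm of the image of $\sigma_\nu$ in $\det F_\beta$ in two ways:
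\[
\log\|\sigma_\nu\|^2_h+\tr_s(N\log\Delta_\beta|F_\beta)=\log\|\sigma_\nu\|_0^2+\tr_s(P_*|K_\nu)\log\beta+o(1),
\]
with zero eigenvalues omitted. Since $-\int_1^\infty e^{-ty}\,dt/t=\log y+\gamma+o(1)$ as $y\to0$, we conclude that
\[
\Lambda_\nu-\tr_s(P_*|K_\nu)\log\beta\longrightarrow\Lambda^0_\nu\qquad(\beta\to0).
\]
At $b=0$ the operator $P_*$ commutes with $d_h$, so $\tr_s(P_*|K_\nu)=\tr_\nu(P_*e^{-\Delta_0})$. Proposition \ref{prop:var} now gives
\[
\Lambda_\nu\big|_{\beta=1}=\Lambda_\nu^0+\int_0^1\tr_\nu\big(P_*(e^{-\Delta_\beta}-e^{-\Delta_0})\big)\frac{d\beta}\beta .
\]
Multiply by $\lambda e^{-rx}$ and sum over $\nu$, which \eqref{eq:trace} permits. This is \eqref{eq:adiabatic}, with $\chi_g(x)E(a,x)=\sum_\nu\lambda e^{-rx}\Lambda_\nu^0$.

\subsection{The harmonic oscillator}
At $b=0$ the variables separate, so $E=\sum_jE_j$. Fix $j$, and put
\[
\lambda=\lambda_j,\qquad \xi=q_jx,\qquad u=\lambda e^{-\xi},\qquad \varepsilon=aq_j/x,
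\]
so that $acq_j=\xi+\varepsilon$. The monomial $z_j^k$ contributes the factor $a^{-1/2}k!\,(cq_j)^{-k-1}$ to the squared norm. In the variable $z_j$, the $(0,1)$-forms have an eigenbasis indexed by $k\ge0$ and $k'\ge1$, with eigenvalue $(\xi+\varepsilon)k'$. On this eigenform $ge^{-xQ}$ acts by $u^{k-k'}$, relative to the ground state. Summing the three terms of $\Lambda^0_\nu$, we get
\[
E_j=\sum_{k\ge1}u^k\log k-\frac{\log(cq_j)}{1-u}-\frac{\log a}2+\sum_{k'\ge1}u^{-k'}\int_1^\infty e^{-t(\xi+\varepsilon)k'}\frac{dt}t+\frac\gamma{\lambda e^{\theta_j^0}-1}.
\]
As $a\to0$, the fourth term equals
\[
\int_\varepsilon^\infty\frac{dy}{(\lambda e^y-1)(y+\xi)}=\int_0^\infty\frac{G_\lambda(y)}{y+\xi}\,dy+\frac{\epsilon_\lambda}\xi\log\frac{\xi^2}{aq_j^2}+o(1).
\]
Since $1/(1-u)=\epsilon_\lambda/\xi-G_\lambda(-\xi)$, this gives \eqref{eq:E} with $R=\sum_j(R_{j,1}+R_{j,2})$, where
\[
R_{j,1}=\sum_{k\ge1}u^k\log k+\epsilon_\lambda\frac{\gamma+\log\xi}\xi,\qquad
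R_{j,2}=\int_0^\infty\frac{G_\lambda(y)}{y+\xi}\,dy+(\gamma+\log\xi)\,G_\lambda(-\xi).
\]

For small $\xi$, the polylogarithm has the classical expansion
\[
\sum_{k\ge1}u^kk^{-s}=\epsilon_\lambda\Gamma(1-s)\xi^{s-1}+\sum_{k\ge0}L(s-k,\lambda)\frac{(-\xi)^k}{k!}.
\]
Differentiating at $s=0$ gives $R_{j,1}=-L'(0,\lambda)+L'(-1,\lambda)\xi+O(\xi^2)$.

On $0<\Re s<1$, the integral in $R_{j,2}$ has Mellin transform $\frac\pi{\sin\pi s}\Gamma(s)L(s,\bar\lambda)$ in $\xi$. Shift the contour in the inversion formula to $\Re s=-\frac32$. For $k=0,1$, the residue at $s=-k$ is
\[
\xi^k\big((k-\gamma-\log\xi)L(-k,\bar\lambda)+L'(-k,\bar\lambda)\big).
\]
Hence $R_{j,2}=L'(0,\bar\lambda)+\big(L'(-1,\bar\lambda)+L(-1,\lambda)\big)\xi+o(\xi)$. This proves \eqref{eq:R}. \qed

\section{Periods and the Calabi--Yau/Landau--Ginzburg correspondence}\label{sec:appl}

\subsection{The $L^2$ metric: Proof of Theorem \ref{thm:periods}}
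The integral $I$ is defined as a limit, using compactly supported cutoffs that are bounded in $C^\infty$ and tend to $1$. Its existence is part of the argument below. Let $\Pi$ be the projection onto $\ker\Delta_f$. Put $\mathcal G=(\Delta_f+\Pi)^{-1}$ and $d_f=d+d(f+\bar f)\wedge$. A direct computation gives $\{d_f,d_f^*\}=2\Delta_f$.

Let $\psi$ be a real locally Lipschitz function with $|\partial\psi|^2\le\frac34|\nabla f|^2+C$. Choose a compactly supported function $V_0\ge0$ with $\Delta_f+V_0-|\partial\psi|^2\ge1$. Agmon's identity
\[
\Re\langle\Delta_fu,e^{2\psi}u\rangle=\langle(\Delta_f-|\partial\psi|^2)e^\psi u,e^\psi u\rangle,
\]
applied to truncations of $\psi$, shows that $\mathcal G_0=(\Delta_f+V_0)^{-1}$ is bounded on $e^{-\psi}L^2$. A harmonic form satisfies $\phi=\mathcal G_0V_0\phi$. Hence $e^{3|f|/2}(1+|z|)^k\phi\in L^2$ for all $k$.

Now take $\psi=\Re f+k\log(1+|z|)$ and $V=V_0-\Pi$. The identity
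\[
\mathcal G=\mathcal G_0+\mathcal G_0V\mathcal G_0+\mathcal G_0V\mathcal GV\mathcal G_0
\]
shows that $\mathcal G$ is bounded on $e^{-\psi}L^2$. For compactly supported forms, the Hodge decomposition reads
\begin{equation}\label{eq:hodge}
\langle u,u'\rangle=\langle\Pi u,\Pi u'\rangle+\tfrac12\langle\mathcal Gd_fu,d_fu'\rangle+\tfrac12\langle\mathcal Gd_f^*u,d_f^*u'\rangle .
\end{equation}
By cutting off, it extends to smooth forms with $u,d_fu,d_f^*u\in e^{-\psi}L^2$ and $u',d_fu',d_f^*u'\in e^\psi L^2$.

With $Y$ and $\vartheta$ as in Proposition \ref{prop:hodge}, take
\[
u'=e^{\bar f}\omega',\qquad u=e^{-\bar f}\omega_{(l)},\qquad \omega_{(l)}=\big(1-\{d+df\wedge,\vartheta\iota_Y\}\big)^l\omega .
\]
Then $d_f^*u'=0$ and $d_fu=0$. Near infinity $\omega_{(l)}=(-\mathcal L_Y)^l\omega$, where $\mathcal L_Y=\{d,\iota_Y\}$. By Lemma \ref{lem:growth}, the $i$-th derivatives of $Y$ are $O(|\nabla f|^{-1+i(1-2\delta)})$. So each application of $\mathcal L_Y$ gains a factor $|\nabla f|^{-2\delta}$. Choosing first $k$ and then $l$ large, we get $\langle u,u'\rangle=\langle\Pi u,\Pi u'\rangle$ from \eqref{eq:hodge}.

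The $(n,0)$-part of $\omega_{(l)}$ is $(1-(\partial+df\wedge)\vartheta\iota_Y)^l\omega$. Thus $\langle u,u'\rangle$ is $I(\omega,\omega')$ after $l$ integrations by parts. Also, $u-e^{-\bar f}\omega=d_f(e^{-\bar f}\eta)$ with $\eta$ of polynomial growth, and $\Pi$ kills this form. Therefore
\begin{equation}
I(\omega,\omega')=\langle\Pi e^{-\bar f}\omega,\Pi e^{\bar f}\omega'\rangle .
\end{equation}
The decay of harmonic forms lets us expand the exponentials. Since $\bar f$ lowers the charge by $1$, the two bases $\Pi e^{\pm\bar f}\omega_i$ are unitriangular in terms of the $\Pi\omega_i$. Hence $D_{r,\lambda}$ is the product of the Gram determinants of the sectors $(r,\lambda),(r-1,\lambda),\dots$. \qed

\subsection{The resultant: Proof of Corollary \ref{cor:hom}}
For $k<n$ the complex of charge $k/d-n/2$ is zero. For $k>n(d-1)$ it is acyclic. By Cayley's theorem \cite[Chapter 13]{GKZ}, its determinant in the monomial bases is then the resultant, up to sign; that is, $V_k=|\Res(f_1,\dots,f_n)|^{-2}$. We have
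\[
\sum_{k>n(d-1)}e^{-(k/d-n/2)x}=\frac dx-\Big(l+\frac12\Big)+\frac{l^2+l+\frac16}{2d}\,x+O(x^2),\qquad
\frac{\chi_1(x)}{\chi_1(0)}=1+\frac{l\,x^2}{12d}+O(x^4).
\]
Insert these in the definition of $\tau_1(f)$, and apply Theorem \ref{thm:main}. \qed

\subsection{Weighted hypersurfaces: Proof of Theorem \ref{thm:CY}}
Let $\mathcal P$ be the space of polynomials of the given weights and degree. Let $\mathcal P^\circ$ be the Zariski open subset of those with an isolated critical point. Call $j$ \emph{heavy} if $w_j>1$, and let $a_j$ be the coefficient of $z_j^{d/w_j}$. For heavy $j$, no monomial $z_j^kz_i$ with $i\ne j$ has degree $d$, so $a_j\neq0$ on $\mathcal P^\circ$. Hence $X_f$ avoids the orbifold points and is smooth. Since $\prod w_j$ divides $\sum w_j$, we may assume $w_1=1$.

Let $\mathcal E(f)$ be the left side of the asserted formula minus $\log\tau_{\rm BCOV}(X_f)$. By Theorem \ref{thm:main} it is continuous on $\mathcal P^\circ$. As in \cite{TY2}, we conclude from the geometry of the discriminant, but no estimate near it is needed.

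\emph{Step 1: $\mathcal E$ is invariant under diagonal changes of variables.}
Let $\mathsf A=\operatorname{diag}(t_j)$. Pullback by $\mathsf A$ is an isomorphism between the Koszul complexes of $f$ and $f\circ\mathsf A$. It preserves $I$, and hence the Gram determinants. It multiplies a monomial form by $\prod t_j^{\deg_j}$, where $\deg_j$ counts $z_j$ and $dz_j$. Counting monomials,
\[
\tr_s(g\deg_je^{-xQ}|K)=\chi_g(x)\Big(\frac{\text{const}}x+G_{\lambda_j}(\theta_j^0)-G_{\lambda_j}(-q_jx)\Big).
\]
So for any $f$ and $g$, Theorem \ref{thm:main} gives
\begin{equation}\label{eq:scaling}
\log T_g(f\circ\mathsf A)=\log T_g(f)-\chi_g(0)\sum_jL(-1,\lambda_j)\log|t_j|^2 .
\end{equation}

Let $\chi_{g,g'}=\prod(1-1/q_i)$, the product over the $i$ fixed by both $g$ and $g'$. Expanding the product writes $\chi_{g,g'}$ as a linear combination of indicator functions of sets $G\times G$, with $G\subset\mu_d$ a subgroup. Since $\sum_{\lambda^k=1}L(-1,\lambda)=-k^2/12$, the sum of $L(-1,\lambda_j(g))$ over the pairs $(g,g')\in G\times G$ with $\lambda_j(g')=1$ is $-|G|^2/12$. So the double sum in the theorem changes by $\frac1{12d}\sum\chi_{g,g'}\log|\det\mathsf A|^2$.

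We have $\frac1d\sum\chi_{g,g'}=\chi(X_f)$, which is Vafa's formula \cite{Va}. Indeed, the complement of $X_f$ is $\{f=1\}/\mu_d$, so $\chi(X_f)=n-1+\frac1d\sum_g\chi_{g,1}$. The $d-n$ elements $g'\ne1$ that fix a heavy axis contribute $0$, and the other $n-1$ contribute $1$ each. Finally, $\log\|\eta_f\|^2$ changes by $-\log|\det\mathsf A|^2$. This proves the invariance.

\emph{Step 2: $\mathcal E$ is a constant plus a real linear combination of terms $\log|p|$, with $p$ a polynomial on $\mathcal P$.}
Write $\equiv$ for equality modulo such functions. By \eqref{eq:scaling}, the terms with $g'\ne1$ are $\equiv0$. The determinant of a based complex is rational in $f$. So Theorem \ref{thm:main} and Lemma \ref{lem:rational} give
\begin{equation}\label{eq:LGside}
\frac1d\sum_g\log T_g(f)\equiv(-1)^n\sum_{\alpha=1}^{n-1}\Big(\alpha-\frac n2\Big)\log\mathsf G_\alpha,
\end{equation}
where $\mathsf G_\alpha$ is the Gram determinant of a monomial basis of the part of $\Omega_f$ of integer weight $\alpha$.

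Over a chart of $\PP(w)$, there is a fiber coordinate $p$ on $(\C^n\setminus0)/\mu_d$ in which $f=pF$. A form $\omega$ of weight $\alpha$ is then $p^{\alpha-1}dp\wedge\eta$, and $\eta/F^\alpha$ is a global meromorphic form on $\PP(w)$. By the Griffiths--Steenbrink theorem \cite{St}, its residue lies in $F^{n-1-\alpha}H^{n-2}_{\rm prim}(X_f)$. This identifies the weight $\alpha$ part of $\Omega_f$ with $H^{n-1-\alpha,\alpha-1}_{\rm prim}(X_f)$.

Fourier inversion in $p$ turns $I(\omega,\omega')$ into $\int(\partial^{\alpha-1}\dbar^{\alpha'-1}\delta_0)(F)\,\eta\wedge\bar\eta'$, where $\delta_0$ is the Dirac distribution on $\C$. This in turn is the coefficient of $\log\varepsilon$ in
\[
\int_{\|F\|>\varepsilon}\frac\eta{F^\alpha}\wedge\overline{\Big(\frac{\eta'}{F^{\alpha'}}\Big)},
\]
for any smooth norm. Both statements hold up to nonzero factors $c_\alpha c'_{\alpha'}$ independent of $f$. By Stokes' theorem, this coefficient is unchanged if we add to either meromorphic form the differential of a smooth form with poles along $X_f$. We may thus reduce both forms to logarithmic poles. The coefficient is then a constant times the cup product of the first residue with the conjugate of the second.

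By Theorem \ref{thm:periods} and the Hodge--Riemann relations, $\mathsf G_\alpha$ is therefore a constant times the Gram determinant for the Hodge metric. In particular $\sum\log\mathsf G_\alpha\equiv0$, by Serre duality. On the Calabi--Yau side, \cite[Theorem 2.3]{EFM} gives
\[
\log\tau_{\rm BCOV}(X_f)\equiv\frac{\chi(X_f)}{12}\log\|\eta_f\|^2-\sum_{p,q}(-1)^{p+q}p\log\|\eta_{p,q}\|^2_{L^2},
\]
for any nonzero rational sections $\eta_{p,q}$ of $\det H^{p,q}(X_f)$ over $\mathcal P^\circ$. The rest of the cohomology is spanned by powers of the hyperplane class, which have constant norm. Setting $p=n-1-\alpha$ and comparing with \eqref{eq:LGside}, we get $\mathcal E\equiv0$.

\emph{Step 3: $\mathcal E$ is constant.}
Since $\mathcal E$ is continuous, only equations of divisors in $\mathcal P\setminus\mathcal P^\circ$ can occur in Step 2. If $z\neq0$ is not on a heavy axis, the linear map $f\mapsto\nabla f(z)$ is onto. To see this, suppose first that $z_i\ne0$ with $w_i=1$, and use the monomials $z_i^{d-w_j}z_j$. Otherwise two heavy coordinates $z_i,z_k$ are nonzero. Use their pure powers and, for each other $j$, a monomial $z_jz_i^uz_k^{u'}$ of degree $d$. One exists because $w_i,w_k$ are coprime and $d-w_j\ge w_iw_k-1$.

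Thus the pairs $(z,f)$ with $z$ of this kind and $\nabla f(z)=0$ form a vector bundle over an irreducible variety. The closure $\Sigma$ of its image in $\mathcal P$ is irreducible, and
\[
\mathcal P\setminus\mathcal P^\circ=\Sigma\cup\bigcup_{j\text{ heavy}}\{a_j=0\}.
\]
Hence $\mathcal E=C+c_0\log|p_\Sigma|+\sum c_j\log|a_j|$. Here $p_\Sigma$ is an equation of $\Sigma$, omitted if $\Sigma$ is not a divisor.

The Fermat polynomial is not in $\Sigma$, but it falls into $\Sigma$ when $z_1^d$ is removed. So $p_\Sigma$ involves the coefficient of $z_1^d$, and rescaling $z_1$ multiplies it by a positive power of $t_1$. Step 1 gives $c_0=0$. Rescaling each heavy $z_j$ then gives $c_j=0$. \qed

\end{document}
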